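\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\ev}{\operatorname{ev}}

\title{Waist inequalities for K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the area form of Gromov's waist conjecture for K\"ahler metrics in all dimensions. Every compact K\"ahler manifold of complex dimension $n$ and average scalar curvature $\bar R>0$ maps continuously to $\bR^{2n-2}$ with all fibers of area at most $C_n/\bar R$. No projectivity, topological bound, or pointwise curvature bound is assumed. We also prove sharp K\"ahler versions of Gromov's $K$-area inequality and of Llarull's inequality for area-contracting maps, without a spin hypothesis. Equality in either of them forces the manifold to be $\bC\bP^n$.
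\end{abstract}

\maketitle

\section{Introduction}

A systolic inequality finds one small surface in a manifold. Gromov's waist conjecture \cite{Gro23} predicts that positive scalar curvature fills the whole manifold with small surfaces: a closed Riemannian $N$-manifold with scalar curvature at least $1$ should map to an $(N-2)$-dimensional polyhedron with all fibers of area at most $C_N$. Our main result proves this for K\"ahler metrics, with a Euclidean target and under a bound on the average scalar curvature alone.

\begin{theorem}\label{thm:waist}
For every $n$ there is a constant $C_n$ with the following property. If $(X,\omega)$ is a compact K\"ahler manifold of complex dimension $n$ with average scalar curvature $\bar R(\omega)>0$, then there is a continuous subanalytic map $F:X\to\bR^{2n-2}$ such that
\[
\Area_\omega\bigl(F^{-1}(y)\bigr)\le C_n\,\bar R(\omega)^{-1}\qquad\text{for every }y\in\bR^{2n-2}.
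\]
\end{theorem}

Gromov also conjectured that the fibers can be given bounded diameter. Liokumovich--Maximo \cite{LM23} proved both bounds in dimension three. The diameter bound was recently obtained in all dimensions in \cite{OAI26}. It gives no control on area, and to our knowledge the area bound is open for Riemannian metrics in every dimension $N\ge4$. Theorem~\ref{thm:waist} is stronger than what one can expect for Riemannian metrics: a Euclidean target is already impossible on $\bS^3$, where metrics of scalar curvature at least $1$ have unbounded min-max width \cite{Mon16}.

The starting point of this paper is the work of Tsiamis \cite{Tsi26}, who proved the sharp inequality $\operatorname{sys}_2(X,\omega)\,\bar R(\omega)\le4\pi n(n+1)$ for compact K\"ahler manifolds. Sha \cite{Sha26} had treated surfaces, and Sha--Wang \cite{SW26a} refined the constant in terms of the rational dimension under a pointwise bound. For Riemannian metrics, bounds on the stable $2$-systole were obtained with Dirac operators in \cite{Str26,CHZ26,Tsi26}. These results bound the size of one homology or homotopy class, and they do not bound the waist.

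Two classical inequalities express the smallness of a whole manifold in terms of area. Gromov \cite{Gro96} bounded the scalar curvature by the curvature of any vector bundle with a non-zero Chern number. Llarull \cite{Lla98} showed that a map $f:M^N\to\bS^N$ of non-zero degree has $\min R\le N(N-1)\|\Lambda^2df\|_\infty$. Both proofs need a spin structure. The $\text{spin}^c$ estimates of Goette--Semmelmann \cite{GS01} involve the Ricci form of a comparison metric. For K\"ahler metrics we remove the spin hypothesis, replace the minimum by the average, and find the optimal constants.

\begin{theorem}\label{thm:K-area}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n$ with $\bar R(\omega)>0$.
\begin{enumerate}[(i)]
\item Every smooth Hermitian bundle $E\to X$ with a unitary connection and a non-zero Chern number satisfies
\[
\bar R(\omega)\le 2n(n+1)\,\|R^E\|_\infty .
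\]
\item Every smooth map $f:X\to\bS^{2n}$ of non-zero degree to the unit sphere satisfies
\[
\bar R(\omega)\le n(n+1)\,\|\Lambda^2df\|_\infty .
\]
\end{enumerate}
Both bounds are attained on $(\bC\bP^n,\omega_{\textup{FS}})$. If either is attained, then $X\simeq\bC\bP^n$.
\end{theorem}

For $n\ge2$, the constant $n(n+1)$ is smaller than Llarull's constant $2n(2n-1)$. Both theorems rest on a fibration of $X$ by small Fano varieties, which has the following direct consequences.

\begin{theorem}\label{thm:structure}
Let $(X,\omega)$ be as in Theorem~\ref{thm:K-area}.
\begin{enumerate}[(i)]
\item There is a meromorphic fibration $X\dashrightarrow Y$ whose general fiber has dimension $d\ge1$, is birational to a terminal Fano variety, and has volume at most $C_n\bar R(\omega)^{-d}$.
\item Every point of $X$ lies on a rational curve of area at most $4\pi n(n+1)\bar R(\omega)^{-1}$.
\end{enumerate}
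\end{theorem}

Part $(i)$ extends the volume dichotomy of \cite[Theorem 1.8]{Tsi26} from Fano manifolds to all K\"ahler manifolds. For rational K\"ahler classes, part $(ii)$ is the Miyaoka--Mori theorem with the constant of \cite{JLR25}, and the argument for $(i)$ is familiar from the study of Fujita invariants, cf.~\cite{HJ17}. What we add in Theorem~\ref{thm:structure} is the treatment of transcendental classes and non-projective manifolds.

We do not prove the waist conjecture for arbitrary Riemannian metrics, and we do not bound the diameter of the fibers of $F$. A diameter bound is false under our hypothesis, as long thin metrics of fixed area on $\bC\bP^1$ show. Under a pointwise hypothesis, the existence of a single map with both bounds remains open even for K\"ahler metrics. The constant $C_n$ depends on the boundedness of Fano varieties and is not explicit.

\section{Outline of the paper}

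\subsection{Notation and conventions}

Area means two-dimensional Hausdorff measure, and $C_n$ denotes constants depending only on $n$. A \textbf{fibration} is a surjective holomorphic map with connected fibers. The norm $\|R^E\|_\infty$ is the supremum of the operator norms of $R^E(v,w)$ over orthonormal pairs $v,w$, and $\|\Lambda^2df\|_\infty$ is the largest factor by which $f$ expands the area of a $2$-plane.

Write $\alpha=[\omega]$. A holomorphic curve $C$ has area $\alpha\cdot C$, and the average of the Riemannian scalar curvature is $\bar R(\omega)=4\pi n\,(c_1(X)\cdot\alpha^{n-1})/\alpha^n$. The \textbf{pseudo-effective threshold} of $\alpha$ is
\[
e=e(\alpha):=\inf\{t\ge0: K_X+t\alpha\text{ is pseudo-effective}\}.
\]
A non-zero pseudo-effective class pairs positively with $\alpha^{n-1}$. Hence, when $\bar R(\omega)>0$,
\begin{equation}\label{eqn:threshold}
e\ge\frac{\bar R(\omega)}{4\pi n},\qquad\text{with equality only if } c_1(X)=e\alpha .
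\end{equation}
We prove all three theorems with $4\pi n\,e$ in place of $\bar R(\omega)$. In that form they apply to every uniruled compact K\"ahler manifold, including those of \cite{SW26b} that have no K\"ahler metric of positive total scalar curvature.

\subsection{Outline of the arguments}

In Section~\ref{section:birational} we show that the threshold $e$ can be tested on the fibers of the rationally connected fibration. A relative minimal model program then fibers $X$ by Fano varieties on which $e\alpha$ is essentially dominated by the anticanonical class.

Cutting these varieties by hyperplanes gives curves of area at most $C_n/e$, but three obstacles separate this from Theorem~\ref{thm:waist}. If $X$ is not projective, the hyperplanes cannot in general be chosen meromorphically. The curves have base points and degenerate members. Finally, their parameter space can be arbitrarily complicated. In Section~\ref{section:waist} we choose the hyperplanes real-analytically, and we prove a topological result, Theorem~\ref{thm:pencil-to-map}, which removes the other two obstacles at the cost of a dimensional factor. Its tools are collected in Section~\ref{section:subanalytic}.

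In Section~\ref{section:K-area} we observe that a bundle of small curvature is holomorphically trivial on every small rational curve. It therefore descends to the moduli space of these curves, and its Chern numbers vanish.

\section{Preliminaries from birational geometry}\label{section:birational}

We use the following known results.

\begin{theorem}\label{thm:inputs}\leavevmode
\begin{enumerate}[(a)]
\item \textup{(\cite{Ou25,Cam04,GHS03})} If $X$ is compact K\"ahler and $K_X$ is not pseudo-effective, there are a modification $\mu:\tilde X\to X$ and a fibration $f:\tilde X\to Z$ of compact K\"ahler manifolds such that the general fiber of $f$ is rationally connected of positive dimension and $K_Z$ is pseudo-effective.
\item \textup{(\cite{BP08,PT18})} Let $f:\tilde X\to Z$ be a projective fibration of complex manifolds, let $\theta$ be a smooth closed real $(1,1)$-form on $Z$, and let $L$ be a $\bQ$-line bundle with a smooth metric of curvature $\ge-f^*\theta$. If $K_{\tilde X}+L$ is big on the general fiber, then $K_{\tilde X/Z}+L$ has a singular metric of curvature $\ge-f^*\theta$.
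\item \textup{(\cite[Theorem 1.4]{DHP24})} Let $f:\tilde X\to Z$ be a projective fibration of compact K\"ahler manifolds such that $K_{\tilde X}$ is not pseudo-effective on the general fiber. Then the minimal model program over $Z$ with scaling of an $f$-ample $\bQ$-line bundle ends with a Mori fiber space over $Z$.
\item \textup{(\cite{Bir21})} There are integers $\ell,v$, depending only on $n$, such that every terminal Fano variety $G$ of dimension $d\le n$ has $-\ell K_G$ very ample and $(-K_G)^d\le v$.
\item \textup{(\cite{JLR25})} Let $G$ be a projective variety of dimension $d$, let $H$ be a nef divisor, and let $C$ be a curve in the smooth locus with $K_G\cdot C<0$. Each point of $C$ lies on a rational curve of $H$-degree at most $(d+1)(H\cdot C)/(-K_G\cdot C)$.
\end{enumerate}
\end{theorem}

Part $(b)$ is the positivity of the relative Bergman kernel metric, and is usually stated for $\theta=0$. The general case follows by working over balls in $Z$, since this metric commutes with twisting by functions from the base. Its use below, together with the pseudo-effectivity of $K_Z$, follows an idea of Cao--H\"oring \cite{CH20}. The next argument is taken from Claudon--H\"oring \cite{CH24}.

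\begin{lemma}\label{lemma:rational}
Let $f$ be as in Theorem~\textup{\ref{thm:inputs}}$(a)$. The K\"ahler classes of the form $L+f^*\beta$, with $L$ a $\bQ$-line bundle and $\beta\in H^{1,1}(Z;\bR)$, are dense in the K\"ahler cone of $\tilde X$. Each such $L$ is $f$-ample, so $f$ is projective.
\end{lemma}

\begin{proof}
Let $k$ be the dimension of the general fiber. This fiber has no holomorphic forms of positive degree, so a holomorphic $2$-form $\sigma$ on $\tilde X$ is the pullback of a form on a Zariski open subset of $Z$. That form extends to $Z$, because it is a constant multiple of the closed $(2,0)$-current $f_*(\sigma\wedge\tilde\omega^k)$, for $\tilde\omega$ a K\"ahler form.

A rational class $w$ close to a given K\"ahler class can therefore be written as $w=\alpha'+f^*\gamma$, with $\alpha'$ K\"ahler and $\gamma$ of type $(2,0)+(0,2)$. The integral $u$ of $w^k$ over a fiber is a positive rational number, and
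\[
f_*(w^{k+1})=f_*(\alpha'^{k+1})+(k+1)u\gamma .
\]
Thus the rational class $L:=w-f^*f_*(w^{k+1})/((k+1)u)$ equals $\alpha'-f^*\beta$, where $\beta=f_*(\alpha'^{k+1})/((k+1)u)$ has type $(1,1)$. The Lefschetz theorem on $(1,1)$-classes completes the proof.
\end{proof}

\begin{proposition}\label{prop:fano}
Let $0<t<e(\alpha)$. There are a bimeromorphic map $X\dashrightarrow X'$ and a projective fibration $h:X'\to Y$ of compact normal varieties with the following properties. The space $X'$ is terminal, and the general fiber $G$ of $h$ is a terminal Fano variety of dimension $d\ge1$. There is a dense Zariski open set $X'_0\subset X'$, identified with an open subset of $X$, such that for every irreducible curve $C'\subset G$ meeting $X'_0$, the transforms $C,G_X\subset X$ of $C',G$ satisfy
\begin{equation}\label{eqn:degrees}
\alpha\cdot C\le t^{-1}(-K_G\cdot C'),\qquad \alpha^d\cdot G_X\le t^{-d}(-K_G)^d .
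\end{equation}
Moreover, $h$ is defined over the base $Z$ of the projective fibration $f:\tilde X\to Z$ above.
\end{proposition}

\begin{proof}
Since $e>0$, Theorem~\ref{thm:inputs}$(a)$ applies. By Lemma~\ref{lemma:rational}, we can choose $\alpha'=L+f^*\beta$ arbitrarily close to $\mu^*\alpha$ with $\alpha'-\mu^*\alpha$ K\"ahler. The pseudo-effective cone of $X$ is closed and does not contain $K_X+t\alpha$. Pushing forward by $\mu$, we see that for $\alpha'$ close enough to $\mu^*\alpha$,
\begin{equation}\label{eqn:not-psef}
K_{\tilde X}+t\alpha'\quad\text{is not pseudo-effective.}
\end{equation}

Run the minimal model program over $Z$ with scaling of $L$. It ends with $\tilde X\dashrightarrow X'$ and a Mori fiber space $h:X'\to Y$. Let $L'$ be the transform of $L$ and let $\tau>0$ be the last scaling constant. Then $K_{X'}+\tau L'$ is nef over $Z$ and numerically trivial on the fibers of $h$. Every step of the program is $(K+\tau L)$-non-positive, so $K_{\tilde X}+\tau L$ is pseudo-effective on the general fiber of $f$.

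For rational $\lambda>\tau$, the class $K_{\tilde X}+\lambda L$ is then big on the general fiber. By Theorem~\ref{thm:inputs}$(b)$, the class $K_{\tilde X/Z}+\lambda\alpha'$ is pseudo-effective. Adding $f^*K_Z$ shows that $K_{\tilde X}+\lambda\alpha'$ is pseudo-effective. Comparing with \eqref{eqn:not-psef} gives $\tau\ge t$.

Let $r$ and $r'$ be the maps from a common resolution to $\tilde X$ and $X'$. Since $L$ is $f$-ample, the negativity lemma gives $r^*L=r'^*L'-D$ with $D$ effective and $r'$-exceptional. Take $X'_0$ so that all these birational maps are isomorphisms over it. If $\tilde C\subset\tilde X$ is the transform of $C'$, then $\tilde C$ lies in a fiber of $f$, and
\[
\alpha\cdot C\le\alpha'\cdot\tilde C=L\cdot\tilde C\le L'\cdot C'=\tau^{-1}(-K_G\cdot C').
\]
On the transform of $G$ in the resolution, $r^*L$ is nef and $r'^*L'-r^*L$ is effective. Monotonicity of the volume gives the second inequality in the same way.
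\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Part $(i)$ follows from \eqref{eqn:degrees} with $t=e/2$, Theorem~\ref{thm:inputs}$(d)$, and \eqref{eqn:threshold}.

For $(ii)$, fix $t<e$. A general point of $G$ lies on a complete intersection curve in the smooth locus of $G$. By Theorem~\ref{thm:inputs}$(e)$ with $H=-K_G$, it lies on a rational curve of anticanonical degree at most $d+1$. Hence:
\begin{equation}\label{eqn:covering}
\parbox{0.82\textwidth}{a general point of $\tilde X$ lies on a rational curve that is contained in a fiber of $f$ and has $\mu^*\alpha$-degree at most $(n+1)/t$.}
\end{equation}
Rational curves of bounded area in $X$ subconverge to connected unions of rational curves. Letting the point tend to an arbitrary point of $X$, and letting $t\uparrow e$, proves $(ii)$.
\end{proof}

\section{Preliminaries from subanalytic geometry}\label{section:subanalytic}

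All manifolds in this section are compact, real-analytic, and analytically embedded in a Euclidean space. \textbf{Definable} means globally subanalytic. We use the standard properties of definable sets \cite{DM96}, including dimension theory, local conic structure, the Tietze extension theorem, and the uniform bound on the finite members of a definable family. Let $X\subset\bR^L$ carry any smooth Riemannian metric.

\begin{lemma}\label{lemma:small}
Let $S_j\subset X$ be members of a single definable family, each of dimension at most $2$. Suppose that all limit points of sequences $x_j\in S_j$ lie in a compact definable set $Q$ of dimension at most $1$. Then $\Area(S_j)\to0$.
\end{lemma}

\begin{proof}
We may use the Euclidean metric. By the Cauchy--Crofton formula, $\Area(S_j)$ is the integral of $\#(S_j\cap P)$ over the affine planes $P$ of codimension two. For almost every $P$ this number is finite, and it is then bounded independently of $j$ and $P$. The sets $S_j$ eventually lie in any neighborhood of $Q$, and the planes meeting $Q$ have measure zero.
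\end{proof}

\begin{lemma}\label{lemma:generic}
Let $(T_a)$ be a definable family of sets of dimension at most $r$, with parameter space of dimension at most $m$, and let $1\le k\le r$. On its total space, let $x$, $w$, $\lambda$ be definable maps to $X$, to $\bR^k$, and to the invertible diagonal $k\times k$ matrices. For almost every polynomial map $g:\bR^L\to\bR^k$ of degree at most $m+k$, all the sets
\[
x\bigl(\{\xi\in T_a:\lambda(\xi)\,g(x(\xi))+w(\xi)=c\}\bigr),\qquad c\in\bR^k,
\]
have dimension at most $r-k$. The same holds for any larger degree bound.
\end{lemma}

\begin{proof}
Put $K=m+k+1$. The tuples $(a,c,\xi_1,\dots,\xi_K)$ with $\xi_i\in T_a$ and distinct points $x(\xi_i)$ form a set of dimension at most $m+k+Kr$. For each tuple, the $K$ equations impose $Kk$ independent affine conditions on $g$, by interpolation. So for almost every $g$, the tuples that solve them form a set of dimension at most $m+k+K(r-k)$. One set of dimension at least $r-k+1$ would give a set of solutions of dimension at least $K(r-k+1)$, which is larger.
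\end{proof}

\begin{lemma}\label{lemma:projection}
For every $m\ge2$ there is an integer $k_m$ with the following property. Let $B$ be an $m$-manifold and let $\Delta\subset B$ be a closed definable set of dimension at most $m-2$. Then there is an analytic map $p:B\to\bR^{m-1}$ such that every fiber of $p$ has dimension at most $1$, has at most $2k_m$ half-branches at each point, and contains at most $m-1$ points of $\Delta\cup\operatorname{Crit}(p)$.
\end{lemma}

\begin{proof}
Take $(p,l):B\to\bR^{m-1}\times\bR$ to be a generic polynomial map of high degree, and apply parametric transversality to jets and multijets.

By Tougeron's theorem \cite{Tou72}, the $k$-jets of germs $(\bR^m,0)\to(\bR^m,0)$ whose local algebra has dimension greater than $k$ form an algebraic set whose codimension tends to infinity with $k$. Choose $k_m$ so that this codimension exceeds $m$. Then $(p,l)$ is at most $k_m$-to-one near each point. Hence the fibers of $p$ have dimension at most $1$. The function $l$ is strictly monotone along each half-branch, so there are at most $2k_m$ of them.

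The $1$-jets of $p$ that are singular or based in $\Delta$ have codimension at least $2$. Having $m$ such points in one fiber is a condition of codimension at least $2m+(m-1)^2>\dim B^m$, so it does not occur.
\end{proof}

\section{Waist inequalities from pencils}\label{section:waist}

The following notion retains the features of a meromorphic fibration by curves that we need. Dimensions in it are real.

\begin{definition}\label{def:pencil}
Let $X$ be a compact analytic manifold of dimension $m+2$ with a smooth Riemannian metric. A \textbf{pencil of area $A>0$} on $X$ consists of a compact analytic $m$-manifold $B$ and compact definable sets $\Gamma\subset X\times B$, $\Lambda\subset X$, $\Delta\subset B$, subject to the following conditions. We write $C_b=\{x:(x,b)\in\Gamma\}$.
\begin{enumerate}[(a)]
\item The sets $C_b$ cover $X$, and each has dimension at most $2$.
\item Over $X\setminus\Lambda$, the set $\Gamma$ is the graph of an analytic map $q:X\setminus\Lambda\to B$. The remaining part $\Gamma_\Lambda:=\Gamma\cap(\Lambda\times B)$ has dimension at most $m$.
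\item We have $\dim\Delta\le m-2$. For $b\notin\Delta$, the set $C_b\cap\Lambda$ is finite and $\Area(C_b)\le A$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:pencil}
A compact K\"ahler manifold $(X,\omega)$ of complex dimension $n\ge2$ with $e>0$ carries a pencil of area $C_n/e$, with $m=2n-2$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:fano} with $t=e/2$, and let $\ell,v$ be as in Theorem~\ref{thm:inputs}$(d)$. After replacing $Y$ by a smooth model, the sheaf $h_*\cO(-\ell K_{X'})$ induces a vector bundle $\cE\to Y$ with general fiber $H^0(G,-\ell K_G)$. Let $X_1\to X$ be a smooth modification on which the maps to $Y$ and to $\bP(\cE)$ are holomorphic. Write $y(x)\in Y$ for the image of $x\in X_1$.

\smallskip\noindent\textbf{Step 1: all hyperplanes at once.}
Let $W\to Y$ be the total space of $\cE^{\oplus d}$, let $\bar W$ be its projective completion, and put $X_W=X_1\times_Y\bar W$. Consider the dominant meromorphic map
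\[
X_W\dashrightarrow\bar W\times\bC\bP^{d-1},\qquad (x,\sigma)\longmapsto\bigl(\sigma,[\sigma_1(x):\dots:\sigma_d(x)]\bigr).
\]
Its general fiber is the transform of an intersection of $d-1$ general members of $|-\ell K_G|$. By \eqref{eqn:degrees}, the image of this curve in $X$ has area at most $A:=2\ell^{n-1}v/e$.

By Hironaka's flattening theorem \cite{Hir75}, there is a smooth modification $\bar B\to\bar W\times\bC\bP^{d-1}$ such that the graph $\bar\Gamma\subset X_W\times\bar B$ has fibers of complex dimension one over $\bar B$. Choose a proper analytic subset $\bar\Lambda\subset X_W$ outside which $\bar\Gamma\to X_W$ is an isomorphism, and which contains the preimage of the exceptional locus of $X_1\to X$. Its preimage $\bar\Gamma_{\bar\Lambda}\subset\bar\Gamma$ has complex dimension at most $\dim\bar B$. Hence there is a proper analytic subset $\bar\Delta\subset\bar B$ outside which the fibers of $\bar\Gamma$ meet $\bar\Lambda$ in finite sets and have images of area at most $A$.

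\smallskip\noindent\textbf{Step 2: a real-analytic choice.}
By Cartan's Theorem A for real-analytic bundles, some finite-dimensional space of real-analytic sections of $W\to Y$ spans every fiber. By Sard's theorem, a generic section $\sigma$ in this space is transverse to $\bar B\to\bar W$, and to the maps to $\bar W$ from the strata of $\bar\Delta$ and of $\bar\Gamma_{\bar\Lambda}$.

Let $B\subset\bar B$ be the preimage of $\sigma(Y)$, and let $\Delta=\bar\Delta\cap B$. Then $B$ is a compact analytic manifold of real dimension $2\dim Y+2(d-1)=m$, and $\dim\Delta\le m-2$. The part of $\bar\Gamma_{\bar\Lambda}$ over $B$ has real dimension at most $m$.

Identify $X_1$ with $\{(x,\sigma(y(x)))\}\subset X_W$. The part of $\bar\Gamma$ over $B$ is then a subset of $X_1\times B$ that surjects onto $X_1$ and is a graph over $X_1\setminus\bar\Lambda$. Let $\Gamma$ be its image in $X\times B$, and let $\Lambda$ be the image of $X_1\cap\bar\Lambda$ in $X$. These data satisfy Definition~\ref{def:pencil}.
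\end{proof}

The main step is now purely real. It contains the existence of maps $B^m\to\bR^m$ whose multiplicity is bounded in terms of $m$, a phenomenon studied by Gromov \cite{Gro10}.

\begin{theorem}\label{thm:pencil-to-map}
For every $m\ge2$ there is a constant $c_m$ with the following property. If $X^{m+2}$ carries a pencil of area $A$, then there is a continuous definable map $F:X\to\bR^m$ whose fibers all have area at most $c_mA$.
\end{theorem}

\begin{proof}
The first $m-1$ coordinates of $F$ will have three-dimensional fibers, which away from $\Lambda$ are one-parameter unions of the surfaces $C_b$. We construct the last coordinate locally over $\bR^{m-1}$, and we patch the local functions by taking a maximum.

Put $\ve=A/4$. Adding a point to $\Lambda$, we may assume that it is not empty. Take $p:B\to\bR^{m-1}$ from Lemma~\ref{lemma:projection}, and write
\[
I_y=p^{-1}(y)\subset B,\qquad T_y=q^{-1}(I_y)\subset X\setminus\Lambda .
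\]
Then $\dim T_y\le3$. Call a point of $B$ \emph{bad} if it lies in $\Delta\cup\operatorname{Crit}(p)$. Let $\rho$ be the Euclidean distance to $\Lambda$. The parameter $\delta$ always ranges over $\{1,\frac12,\frac13,\dots\}$, and $\eta_\delta:=\max\{0,\min\{1,\rho/\delta-1\}\}$.

\smallskip\noindent\textbf{Step 1: the first $m-1$ coordinates.}
For a polynomial map $g=(g',g_0):X\to\bR^{m-1}\times\bR$, define the continuous map
\[
P_\delta:=\eta_\delta\cdot(p\circ q)+(1-\eta_\delta)\,g':X\longrightarrow\bR^{m-1}.
\]
By Lemma~\ref{lemma:generic}, we can choose $g$ with $|g_0|\le1$ so that the following hold for all $b,y,c,\delta$:
\begin{enumerate}[(G1)]
\item $C_b\cap\{g_0=c\}$ has dimension at most $1$.
\item The points $x\in\Lambda$ with $g_0(x)=c$ and $s\,p(b)+(1-s)g'(x)=y$, for some $(x,b)\in\Gamma$ and $s\in[0,1)$, form a set of dimension at most $1$.
\item $\{\eta_\delta<1,\ P_\delta=y,\ g_0=c\}$ has dimension at most $2$.
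\item $T_y\cap\{g_0+\rho/\delta=c\}$ has dimension at most $2$.
\end{enumerate}
The pairs $(r,k)$ in these four applications are $(2,1)$, $(m+1,m)$, $(m+2,m)$, and $(3,1)$. The second one uses $T=\Gamma_\Lambda\times[0,1)$. Note that (G1) also gives $\dim(T_y\cap\{g_0=c\})\le2$.

Let $Q_{y,c}$ be defined as in (G2), but with $s\in[0,1]$. This set is compact, and we claim that it has dimension at most $1$. The points with $s=1$ lie in the sets $C_b\cap\Lambda\cap\{g_0=c\}$ with $b\in I_y$. These are finite for $b\notin\Delta$. For the finitely many $b\in I_y\cap\Delta$, they have dimension at most $1$ by (G1). This proves the claim.

It follows that, as $\delta\to0$,
\begin{align}
\sup_{y,c}\ \Area\{\eta_\delta<1,\ P_\delta=y,\ g_0=c\}&\longrightarrow0,\label{eqn:small1}\\
\sup_{y,c}\ \Area\bigl(T_y\cap\{\rho\le\delta,\ g_0=c\}\bigr)&\longrightarrow0.\label{eqn:small2}
\end{align}
Indeed, suppose that either limit fails along $(\delta_j,y_j,c_j)$. We may assume that $(y_j,c_j)\to(y,c)$. Since $\Gamma$ is compact and surjects onto $X$, all limit points of the corresponding sets lie in $Q_{y,c}$. This contradicts Lemma~\ref{lemma:small}.

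\smallskip\noindent\textbf{Step 2: the last coordinate, locally.}
Put $\kappa=2(m-1)k_m+2$. We claim that every $y_0\in\bR^{m-1}$ has a compact neighborhood $U$ and a continuous definable function $\varphi:X\to\bR$, equal to $g_0$ near $\Lambda$, such that
\begin{equation}\label{eqn:local}
\Area\bigl(T_y\cap\{\varphi=c\}\bigr)\le\kappa A+3\ve\qquad\text{for all }y\in U,\ c\in\bR.
\end{equation}

Let $b_1,\dots,b_r$ be the bad points of $I_{y_0}$, so $r\le m-1$. Let $D$ be a union of small disjoint closed balls centered at these points. If the balls are small enough, then
\begin{equation}\label{eqn:small3}
\Area\bigl(T_y\cap q^{-1}(D)\cap\{g_0=c\}\bigr)\le\ve\qquad\text{for all }y,c .
\end{equation}
This follows from Lemma~\ref{lemma:small} as before: when the radii tend to zero and $c_j\to c$, the limit points lie in $\bigcup_iC_{b_i}\cap\{g_0=c\}$, which has dimension at most $1$ by (G1).

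The set $I_{y_0}\setminus\{b_1,\dots,b_r\}$ is a $1$-manifold. It consists of at most $(m-1)k_m$ open arcs and of finitely many circles, whose number we do not control. Choose a continuous definable function $\psi$ on $I_{y_0}$ as follows.
\begin{itemize}
\item Near each $b_i$, set $\psi=-2$.
\item Along each arc, let $\psi$ increase strictly from $-2$ to a value above $1$ and then decrease strictly to $-2$, in such a way that $\{\psi\le1\}$ lies in the interior of $D$.
\item On each circle, let $\psi$ have two strictly monotone pieces. Choose the ranges of the different circles to be disjoint intervals above $1$.
\end{itemize}
Every value $c\ge-1$ is then taken at most $\kappa$ times.

Away from the points $b_i$, the map $p$ is a submersion along $I_{y_0}$. So a tubular retraction onto $I_{y_0}$, together with $p$, gives a definable product structure near the part of $I_{y_0}$ outside any small balls about the $b_i$. Extend $\psi$ to be constant along the fibers of this retraction and equal to $-2$ on those balls, and then extend it to $B$ by Tietze's theorem. The set of bad points is closed. Hence, for $y$ in a small compact neighborhood $U$ of $y_0$:
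\begin{equation}\label{eqn:psi}
\#\bigl(I_y\cap\{\psi=c\}\bigr)\le\kappa\ \text{ for }c\ge-1,\qquad I_y\cap\{\psi\le1\}\subset D,\qquad I_y\cap\{\psi\ge-1\}\cap\Delta=\emptyset .
\end{equation}

For $\delta$ small, define on $X\setminus\Lambda$
\[
\varphi:=\max\bigl\{g_0,\ \min\{\psi\circ q,\ g_0+\rho/\delta-1\}\bigr\}.
\]
This equals $g_0$ where $\rho\le\delta$, so it extends continuously to $X$. Also $\varphi\ge-1$. For $y\in U$ and $c\ge-1$, the set $T_y\cap\{\varphi=c\}$ is contained in the union of the following four subsets of $T_y$:
\[
\{\psi\circ q=c\},\quad\{g_0=c,\ \psi\circ q\le1\},\quad\{g_0=c,\ \rho\le\delta\},\quad\{g_0+\rho/\delta=c+1,\ \psi\circ q\ge c\}.
\]

By \eqref{eqn:psi}, the first lies in at most $\kappa$ surfaces $C_b$ with $b\notin\Delta$, so its area is at most $\kappa A$. The second has area at most $\ve$ by \eqref{eqn:psi} and \eqref{eqn:small3}. The third has area at most $\ve$ for small $\delta$, by \eqref{eqn:small2}.

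The fourth has dimension at most $2$ by (G4), and on it $\rho\le(\max\psi+2)\delta$. When $\delta_j\to0$ and $y_j\to y\in U$, the limit points of these sets lie in the compact set
\[
\bigcup\{C_b\cap\Lambda:\ b\in I_y,\ \psi(b)\ge-1\}.
\]
By \eqref{eqn:psi}, this is a union of finite sets over a parameter set of dimension at most $1$. By Lemma~\ref{lemma:small}, the fourth set has area at most $\ve$ for small $\delta$, uniformly in $y\in U$ and $c$. This proves \eqref{eqn:local}.

\smallskip\noindent\textbf{Step 3: patching.}
Let $K\subset\bR^{m-1}$ be a cube containing $p(B)\cup g'(X)$, so that $P_\delta(X)\subset K$ for all $\delta$. Triangulate $K$ so finely that the star of each vertex $j$ lies in one of the neighborhoods from Step 2, and let $\varphi_j$ be the corresponding function. Let $\lambda_j$ be the barycentric coordinates and put $\chi_j=\min\{1,m\lambda_j\}$. At each point of $K$, at most $m$ of the $\chi_j$ are non-zero, and at least one equals $1$.

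Fix $M>2\max_j\|\varphi_j\|_\infty$. Choose $\delta$ so small that every $\varphi_j$ equals $g_0$ on $\{\rho\le2\delta\}$, and so that the supremum in \eqref{eqn:small1} is at most $\ve$. Define
\[
F(x):=\Bigl(P_\delta(x),\ \max_j\bigl[\varphi_j(x)+M\chi_j(P_\delta(x))\bigr]\Bigr).
\]
By the choice of $M$, the maximum is attained at an index $j$ with $\chi_j(P_\delta(x))>0$. Therefore
\[
F^{-1}(y,c)\subset\bigcup_{j:\ \chi_j(y)>0}\{P_\delta=y,\ \varphi_j=c-M\chi_j(y)\},
\]
and the union has at most $m$ terms. On $\{\eta_\delta=1\}$ we have $P_\delta=p\circ q$, so this part of each term has area at most $\kappa A+3\ve$ by \eqref{eqn:local}. On $\{\eta_\delta<1\}$ we have $\varphi_j=g_0$, so this part has area at most $\ve$. The theorem follows with $c_m=m(\kappa+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waist}]
If $n=1$, then $X=\bC\bP^1$ has area $8\pi/\bar R(\omega)$, and the constant map works. If $n\ge2$, combine Proposition~\ref{prop:pencil}, Theorem~\ref{thm:pencil-to-map}, and \eqref{eqn:threshold}.
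\end{proof}

\section{\texorpdfstring{$K$}{K}-area inequalities from rational curves}\label{section:K-area}

A unitary connection defines a holomorphic structure on the pullback of $E$ to any complex curve. The relation between small curvature and triviality on $2$-spheres is classical, cf.~\cite{Gro96}. We need it in families with degenerate members.

\begin{lemma}\label{lemma:descent}
Let $\pi:\mathcal U\to\cB$ be a proper flat family of connected nodal curves of arithmetic genus zero over a reduced complex space. Let $\ev:\mathcal U\to X$ be a holomorphic map such that every fiber has area at most $A$ with respect to $\ev^*\omega$. Suppose that $A\|R^E\|_\infty<2\pi$. Then the spaces of holomorphic sections of $\ev^*E$ along the fibers form a topological vector bundle $E'\to\cB$, and evaluation gives an isomorphism $\pi^*E'\cong\ev^*E$.
\end{lemma}

\begin{proof}
On each component of a fiber, the Chern--Weil formula shows that line subbundles of $\ev^*E$ have degree at most $A\|R^E\|_\infty/2\pi<1$, and that quotient line bundles have degree greater than $-1$. By Grothendieck's splitting theorem, $\ev^*E$ is holomorphically trivial on the component. The fiber is a tree of such components. Hence every vector of $\ev^*E$ extends to a unique holomorphic section along its fiber. It remains to show that this section depends continuously on the vector.

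Let $b_j\to b$, and let $s_j$ be holomorphic sections over $\pi^{-1}(b_j)$ with $\sup|s_j|\le1$. We claim that a subsequence converges uniformly to a holomorphic section over $\pi^{-1}(b)$. Away from the nodes this follows from elliptic estimates.

Near a node, the fibers have the form $\{zw=t_j\}$. In a smooth trivialization of $E$ near the image of the node,
\[
\bar\partial s_j=a_j\,d\bar z+a'_j\,d\bar w,
\]
with $a_j,a'_j$ uniformly bounded. On the neck $\{|z|,|w|\le r\}$, subtract from $s_j$ the Cauchy transform of $a_j$ in the variable $z$ and that of $a'_j$ in the variable $w$. Both transforms are $O(r)$, and what remains is bounded and holomorphic. Its Laurent expansion shows that its oscillation on $\{|z|,|w|\le r^2\}$ is $O(r)$. When $t_j=0$, we apply this to each of the two discs. Thus the $s_j$ are equicontinuous at the nodes, which proves the claim.

Now suppose that the values of holomorphic sections $s_j$ at points $u_j\to u$ converge. The $s_j$ are uniformly bounded. Otherwise, after normalization, they would subconverge to a non-zero holomorphic section vanishing at $u$. By the claim and by uniqueness, they converge to the section with the limiting value at $u$.
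\end{proof}

\begin{proposition}\label{prop:vanishing}
Let $\mu:\tilde X\to X$ be a modification and let $f:\tilde X\to Z$ be a projective fibration of compact K\"ahler manifolds. Suppose that a general point of $\tilde X$ lies on a rational curve that is contained in a fiber of $f$ and has $\mu^*\alpha$-degree at most $A$. If $A\|R^E\|_\infty<2\pi$, then all Chern numbers of $E$ vanish.
\end{proposition}

\begin{proof}
Locally over $Z$, the genus zero stable maps of a given degree to the fibers of $f$ form a closed substack of the product of the base with a Kontsevich space of $\bC\bP^N$, cf.~\cite{FP97}. So these maps form countably many compact analytic Deligne--Mumford stacks, whose coarse spaces are projective over $Z$. By Baire's theorem, there is an irreducible reduced closed substack $\cB$ of non-constant maps of $\mu^*\alpha$-degree at most $A$, whose general member has smooth domain and whose curves cover $\tilde X$.

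Let $\pi:U\to B$ be the induced map between the coarse spaces of the universal curve and of $\cB$, and let $\ev:U\to X$ be the evaluation map. The construction in Lemma~\ref{lemma:descent} is canonical, so it produces a vector bundle on the stack $\cB$. Its Chern classes lie in $H^*(B;\bQ)$.

A polynomial of degree $2n$ in the Chern classes of $E$ equals $a\theta$, where $\theta$ is the class of a point of $X$ and $a$ is the corresponding Chern number. We have shown that $a\ev^*\theta=\pi^*\theta'$ for some $\theta'\in H^{2n}(B;\bQ)$. Let $\xi\in H^2(B;\bQ)$ be ample relative to $Z$, and put $k=\dim_{\bC}U-n$. Since $n+k>\dim_{\bC}B$, we have $\theta'\xi^k=0$. For a general point $x\in X$, it follows that
\[
0=\int_U\pi^*(\theta'\xi^k)=a\int_U\ev^*\theta\cdot\pi^*\xi^k=a\int_{\ev^{-1}(x)}\pi^*\xi^k .
\]
The fiber $\ev^{-1}(x)$ has pure dimension $k$ and lies over a single point of $Z$. It maps generically finitely to $B$, because the general curve is not contracted in $X$. The last integral is therefore positive, and $a=0$.
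\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K-area}]
By \eqref{eqn:covering} and Proposition~\ref{prop:vanishing}, a bundle with a non-zero Chern number has $\|R^E\|_\infty\ge2\pi t/(n+1)$ for every $t<e$. With \eqref{eqn:threshold}, this gives
\[
\|R^E\|_\infty\ge\frac{2\pi e}{n+1}\ge\frac{\bar R(\omega)}{2n(n+1)},
\]
which is $(i)$.

If equality holds, then \eqref{eqn:threshold} shows that $X$ is Fano with $c_1(X)=e\alpha$. Suppose that $X\not\simeq\bC\bP^n$. By Cho--Miyaoka--Shepherd-Barron \cite{CMSB02}, a general point of $X$ then lies on a rational curve of anticanonical degree at most $n$. Proposition~\ref{prop:vanishing}, with $\tilde X=X$ and $Z$ a point, gives $\|R^E\|_\infty\ge2\pi e/n$. This contradicts equality.

For $(ii)$, let $S^+$ be a half-spinor bundle of the unit sphere $\bS^{2n}$. Its top Chern character is non-zero, and its curvature on an orthonormal pair has operator norm $\frac12$. So $E=f^*S^+$ has a non-zero Chern number and $\|R^E\|_\infty\le\frac12\|\Lambda^2df\|_\infty$. Both the inequality and its equality case now follow from $(i)$.

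Finally, normalize $\omega_{\textup{FS}}$ so that lines have area $\pi$ and $\bar R=4n(n+1)$. The bundle $\cO(1)$ has $\|R^E\|_\infty=2$, which attains $(i)$. For $(ii)$, consider the map
\[
f([z_0:z])=\bigl(|z_0|^2-|z|^2,\ 2\bar z_0z\bigr)\in\bS^{2n},\qquad (z_0,z)\in\bC\times\bC^n,\quad|z_0|^2+|z|^2=1 .
\]
It has degree $\pm1$. At distance $r$ from $[1:0]$, it stretches the radial and Hopf directions by $2$ and the remaining directions by $2\cos r$. Thus $\|\Lambda^2df\|_\infty=4$, which attains $(ii)$.
\end{proof}

\end{document}
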